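# The symmetric Gaussian isoperimetric problem in all dimensions: slabs, convexity and finite-dimensional attainment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the symmetric Gaussian isoperimetric conjecture in every dimension for all volumes outside $(1/4,3/4)$. For every volume $v\ne1/2$, we show that the minimal perimeter is independent of the dimension beyond an explicit threshold, and that every minimizer, or its complement, is then convex with real analytic boundary. At volume $1/2$ we determine the dimension-free constant within $4\%$.

## 1. Introduction

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^n$, and let $\varphi,\Phi$ be the one-dimensional Gaussian density and distribution function. We normalize the perimeter by
$$P(E)=(2\pi)^{-n/2}\int_{\partial^*E}e^{-|x|^2/2}\,d\mathcal H^{n-1}.$$
Sets are identified up to null sets. The word *symmetric* means either centrally symmetric ($E=-E$) or unconditional (invariant under all coordinate reflections). All our results hold for both classes. Put
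$$I_n(v)=\min\{P(E):E\subset\mathbb R^n\text{ symmetric},\ \gamma(E)=v\},\qquad I_\infty=\inf_n I_n .$$
Then $I_{n+1}\le I_n$. By taking complements, it suffices to consider $v\ge1/2$.

The problem goes back to Barthe [Ba]. The conjecture [H1, Conjecture 1.3] is that every minimizer is a round cylinder $B^k_r\times\mathbb R^{n-k}$ or the complement of one. The best previous results are the following.

* Barchiesi, Cagnetti and Julin [BCJ] proved that unconditional minimizers have analytic boundary away from the origin and are rigid under their double-arc rearrangement.
* Building on this, Milman [Mi] proved the conjecture for $n=2$.
* For $n\ge3$, minimizers were known only for $v$ sufficiently close to $0$ or $1$. There, by Barchiesi and Julin [BJ], they are slabs or complements of slabs.
* Heilman [H2] proved that if a minimizer has the form $\Omega\times\mathbb R$, then $\Omega$ or its complement is convex. He conjectured that $I_\infty(v)$ is attained in finite dimension whenever $v\ne1/2$.

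We prove three theorems.

**Theorem 1.** *For every $n\ge1$ and $v\in[3/4,1)$, the only symmetric minimizers of volume $v$ are slabs $\{|x\cdot e|<t\}$.*

The threshold $3/4$ cannot be replaced by $0.7$. At that volume $B_r^2\times\mathbb R^{n-2}$ has perimeter $0.4655\ldots$, while the slab has perimeter $0.4663\ldots$.

**Theorem 2.** *Let $v\in(1/2,1)$ and $k(v)=\max\{1,\lfloor 2/\Phi^{-1}(v)^2\rfloor\}$. For every $n\ge k(v)$ we have $I_n(v)=I_\infty(v)$. Moreover, every symmetric minimizer of volume $v$ in $\mathbb R^n$ is, up to rotation, of the form $K\times\mathbb R^{n-k}$, where $k\le k(v)$ and $K\subset\mathbb R^k$ is a bounded convex set with real analytic boundary.*

This proves Heilman's attainment conjecture. For $n\ge k(v)$, it removes the splitting hypothesis of [H2] and the possible singular point of [BCJ], and it extends regularity to centrally symmetric minimizers.

**Theorem 3.** *Let $\theta=0.962$. For every $n$ and every $v\in[1/2,3/4]$,*
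$$I_n(v)\ge\sqrt2\,\theta\,\varphi\big(\Phi^{-1}(v/\theta)\big).$$
*In particular, $I_n(1/2)\ge0.96/\sqrt\pi$.*

For comparison, the perimeters of balls of volume $1/2$ tend to $1/\sqrt\pi$ as $n\to\infty$, and the classical Gaussian isoperimetric inequality gives about $0.707/\sqrt\pi$.

We do not prove the full conjecture. For $1/2<v<3/4$ we do not show that $K$ is a ball, and Theorem 2 does not cover $n<k(v)$.

**Method.** We enlarge the problem by one Gaussian variable of variance $1/2$, on which no symmetry is imposed. If a minimizer depends on this variable, a third variation lowers its perimeter in the next dimension by an amount independent of $n$. This can happen only for finitely many $n$. If a minimizer does not depend on this variable, it is convex. A sharp stability inequality and a volume comparison then bound its rank $k$.

Several tools are borrowed. Translations as test functions come from [MR]. The factor $y^2-1$ and the use of Simons' identity to prove convexity come from [H2] and [Le]. The vector-valued test functions of Section 5 are modelled on [CRR] and [V]; linear deformations are also used in [Mi].

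## 2. A relaxed problem

On $\mathbb R^n\times\mathbb R$, let $\hat\gamma$ be the probability measure with density proportional to $e^{-W}$, where
$$W(x,z)=|x|^2/2+z^2.$$
We again write $P$ for the perimeter weighted by this density. The symmetries act on $x$ only. Let $J_n(v)$ be the least perimeter of a symmetric set of $\hat\gamma$-measure $v$. By BV compactness, minimizers exist and $J_n$ is lower semicontinuous. Testing with products and with the half-spaces $\{z<t\}$ gives
$$J_{n+1}\le J_n\le I_n,\qquad J_n(v)\le\sqrt2\,\varphi(\Phi^{-1}(v))\le1/\sqrt\pi. \tag{1}$$

Let $n\ge8$ and let $E$ be a minimizer for $J_n(v)$. We recall some standard facts. They also hold for minimizers of $I_n(v)$, with $z$ omitted.

**Regularity.** The support of the perimeter measure is the union of an analytic hypersurface $\Sigma$ and a closed set $S$ of Hausdorff dimension at most $\dim\Sigma-7$.

In the centrally symmetric case, $E$ is locally a volume-constrained minimizer off the fixed set $\{x=0\}$, so the usual theory applies there [Ma, Mo]. We include in $S$ all points of the support that lie in the fixed set, which is allowed because $n\ge8$. In the unconditional case, $E$ is an almost-minimizer near every point by the reflection argument of [BCJ, §4]. That argument applies unchanged to our density.

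Let $\nu$ be the outer normal, $A=d\nu$, $H=\operatorname{tr}A$ and $w=\nu\cdot e_z$. Write $\langle f\rangle$ for the average of $f$ with respect to weighted area on $\Sigma$.

**Cutoffs.** Removing the orbit of a small ball and restoring the volume shows that $\Sigma\cap B_r$ has area $O(r^{\dim\Sigma})$, locally uniformly. Cover a compact part of $S$ by balls with $\sum r_i^{\dim\Sigma-6}$ small, and cut off near their orbits and near infinity. This gives invariant, compactly supported Lipschitz functions $\eta_j$ on $\Sigma$ with
$$0\le\eta_j\le1,\qquad\eta_j\to1\text{ a.e.},\qquad\langle|\nabla\eta_j|^6\rangle\to0. \tag{2}$$

**First variation.** There is a constant $a$ such that $H=DW\cdot\nu-a$, where $D$ is the ambient gradient. For compactly supported vector fields $X$,
$$\langle\operatorname{div}_\Sigma X-DW\cdot X\rangle=-a\langle X\cdot\nu\rangle. \tag{3}$$

Take $X=\psi\,p$, where $p=(x,z)$, $\psi=e^{t|p|}\chi(|p|)$, $t>0$, and $\chi$ is a nonincreasing cutoff. This gives $\langle\psi\,(|p|^2-(|a|+t)|p|-n)\rangle\le0$. Hence all exponential moments are finite, and (3) extends to fields that grow at most exponentially together with their derivatives.

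**Second variation.** Put
$$\mathcal L=\Delta_\Sigma-DW\cdot\nabla,\qquad L=\mathcal L+|A|^2+1+w^2,$$
$$Q(f)=\big\langle|\nabla f|^2-(|A|^2+1+w^2)f^2\big\rangle.$$
Then $Q(f)\ge0$ for every invariant, compactly supported Lipschitz $f$ with $\langle f\rangle=0$. Translating $\Sigma$ in the $z$ direction gives $Lw=2w$.

**Lemma 4.** *The function $J_n(v)+\frac12(v-\frac12)^2$ is concave, and $-a$ is a supergradient of $J_n$ at $v$. For $v>1/2$,*
$$v-\tfrac12\le a\le\frac1{1-v},\qquad P(E)\ge\tfrac12v(1-v). \tag{4}$$

*Proof.* Deform $E$ with a smooth invariant normal speed $f$ of compact support and nonzero mean. The perimeter, as a function $U$ of the volume, touches $J_n$ from above at $v$. It satisfies
$$U'(v)=-a,\qquad U''(v)=\frac{Q(f)}{P(E)\langle f\rangle^2}.$$
If $f$ approximates $\eta_j$ with $j$ large, then (1) and (2) give $U''(v)<-1$.

A lower semicontinuous function that has, at every point, an upper support with negative second derivative is concave. This proves the first two assertions. The bounds (4) follow from them, since $J_n(v)=J_n(1-v)$ and $0\le J_n\le1$. ∎

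## 3. Minimizers eventually do not depend on $z$

**Proposition 5.** *For each $v\in(1/2,1)$ there is $\delta(v)>0$ with the following property. If $n\ge8$ and some minimizer for $J_n(v)$ has $w\not\equiv0$, then*
$$J_{n+1}(v)\le J_n(v)-\delta(v).$$

*Proof.* Below, the constants $c,C>0$ and those in $O(\cdot)$ depend only on $v$. We use (4) throughout.

**Step 1: two identities.** Equation (3) with $X=e^{tz}e_z$ reads
$$2\langle ze^{tz}\rangle=\big\langle\big(t(1-w^2)+aw\big)e^{tz}\big\rangle. \tag{5}$$
Integrating the resulting bound on $\frac{d}{dt}\log\langle e^{tz}\rangle$ gives
$$\langle e^{tz}\rangle\le e^{t^2/4+a|t|/2}\qquad(t\in\mathbb R). \tag{6}$$

Next take $X=\big(zx,\,-\frac12(|x|^2-n)\big)$. It satisfies $\operatorname{div}X=DW\cdot X$, so $\langle X\cdot\nu\rangle=0$ by the divergence theorem. Also
$$\operatorname{div}_\Sigma X-DW\cdot X=-\nu\cdot D_\nu X=-z(1-w^2).$$
Thus (3), together with (5) at $t=0$, gives
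$$\langle zw^2\rangle=\langle z\rangle=\tfrac a2\langle w\rangle. \tag{7}$$

**Step 2: the quantities in (7) are not small.** Fix $\zeta=\eta_l$. Since $Lw=2w$, as $j\to\infty$ we have
$$Q(\eta_jw)=\langle w^2|\nabla\eta_j|^2\rangle-2\langle\eta_j^2w^2\rangle\to-2\langle w^2\rangle,\qquad Q(\eta_jw,\zeta)\to-2\langle w\zeta\rangle.$$
Moreover, $Q(\zeta)\le\langle|\nabla\zeta|^2-\zeta^2\rangle$. Apply stability to $\eta_jw-\zeta\langle\eta_jw\rangle/\langle\zeta\rangle$, and let $j\to\infty$ and then $l\to\infty$. We obtain
$$2\langle w^2\rangle\le3\langle w\rangle^2.$$

Let $\sigma=\langle w^2\rangle^{1/2}>0$. By (7), $|w|\le1$, Hölder's inequality and (6),
$$\frac a{\sqrt6}\,\sigma\le|\langle zw^2\rangle|\le\langle|z||w|^{3/2}\rangle\le\langle z^4\rangle^{1/4}\sigma^{3/2}\le C\sigma^{3/2}.$$
Hence $\sigma\ge c$, and therefore
$$|\langle w\rangle|\ge c,\qquad|\langle zw^2\rangle|\ge c. \tag{8}$$

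**Step 3: the competitor.** Let $\Pi(t)$ and $V(t)$ be the perimeter and volume of $E+te_z$. With $g_t=P(E)e^{-2tz-t^2}$, we have $\Pi(t)=\langle g_t\rangle$ and $V'(t)=\langle wg_t\rangle$. Put $\kappa(t)=\langle w^2g_t\rangle$. Equation (5), applied at $-2t$, becomes
$$(\Pi+aV)'(t)=-2t\,\kappa(t). \tag{9}$$
By (8), $|V'(0)|\ge c$ and $|\kappa'(0)|\ge c$. By (6) and $z^2\le e^z+e^{-z}$,
$$|V''(t)|+|\kappa''(t)|\le Ce^{C|t|}. \tag{10}$$

Let $y$ be a new standard Gaussian coordinate, with expectation $\mathbb E$. Put
$$\tau(y)=\varepsilon(y^2-1)+s,\qquad F=\{(x,y,z):(x,z-\tau(y))\in E\}.$$
The set $F\subset\mathbb R^{n+1}\times\mathbb R$ is symmetric. For $|\varepsilon|,|s|\le c$, estimate (10) gives
$$\hat\gamma(F)=\mathbb EV(\tau)=v+V'(0)s+O(\varepsilon^2+s^2).$$
So, for small $\varepsilon$, we can choose $s=O(\varepsilon^2)$ with $\hat\gamma(F)=v$.

The shear defining $F$ multiplies Euclidean area by $(1+\tau'^2w^2)^{1/2}\le1+\frac12\tau'^2w^2$. Using $\mathbb EV(\tau)=v$, (9) and (10), we get
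$$\begin{aligned}
P(F)-P(E)&\le\mathbb E\Big[\tfrac12\tau'^2\kappa(\tau)-2\int_0^\tau t\,\kappa(t)\,dt\Big]\\
&=\kappa(0)\,\mathbb E\big[\tfrac12\tau'^2-\tau^2\big]+\kappa'(0)\,\mathbb E\big[\tfrac12\tau\tau'^2-\tfrac23\tau^3\big]+O(\varepsilon^4).
\end{aligned}$$
In the last line the first expectation equals $-s^2$. Since $\mathbb E\,y^2(y^2-1)=2$ and $\mathbb E(y^2-1)^3=8$, the second equals $(4-\frac{16}3)\varepsilon^3+O(\varepsilon^4)$. Hence
$$P(F)-P(E)\le-\tfrac43\kappa'(0)\varepsilon^3+C\varepsilon^4.$$
Choose $\varepsilon$ with the sign of $\kappa'(0)$ and with $|\varepsilon|$ small, depending only on $v$. ∎

The sequence $J_n(v)$ is nonnegative and nonincreasing. So there is $n_0(v)\ge8$ such that, for $n\ge n_0(v)$, every minimizer for $J_n(v)$ has $w\equiv0$, and is therefore independent of $z$. In particular,
$$J_n(v)=I_n(v)\qquad\text{for }n\ge n_0(v). \tag{11}$$

## 4. Convexity and regularity

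**Proposition 6.** *Let $v>1/2$ and $n\ge n_0(v)$. Every minimizer $E$ for $I_n(v)$ is convex and has analytic boundary.*

*Proof.* Now $\Sigma\subset\mathbb R^n$. With $h=x\cdot\nu$, the equation is $H=h-a$. By (11), $E\times\mathbb R$ is a minimizer for $J_n(v)$, so $a>0$.

Apply the stability of $E\times\mathbb R$ to $f(x)z$, using an even cutoff in $z$. Since $z$ has variance $1/2$, we obtain
$$\langle|\nabla f|^2+(1-|A|^2)f^2\rangle\ge0 \tag{12}$$
for every invariant, compactly supported Lipschitz $f$ on $\Sigma$, with no condition on its mean.

Simons' identity is $\Delta A=\nabla^2H+HA^2-|A|^2A$. Writing $x^\top$ for the tangential part of $x$, we have $\nabla h=Ax^\top$ and $\nabla^2h=\nabla_{x^\top}A+A-hA^2$. Therefore
$$\mathcal LA=(1-|A|^2)A-aA^2.$$
Let $u=\max\{0,-\lambda_{\min}(A)\}$. This function is invariant and locally semiconvex. Comparing it with $-A(e,e)$, where $e$ is a unit eigenvector extended by radial parallel transport, gives
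$$\mathcal Lu\ge(1-|A|^2)u+au^2$$
in the barrier sense, and hence in distributions.

Multiply by $u\zeta^2$, integrate by parts, and use (12) with $f=u\zeta$. The result is $a\langle u^3\zeta^2\rangle\le\langle u^2|\nabla\zeta|^2\rangle$. With $\zeta=\eta_j^3$, Hölder's inequality and (2) give
$$\langle u^3\eta_j^6\rangle\le(9/a)^3\langle|\nabla\eta_j|^6\rangle\to0.$$
Thus $A\ge0$ on $\Sigma$, and consequently
$$|A|\le H=h-a\le|x|-a.$$
In particular, the origin is not in $\overline\Sigma$, and the curvature is locally bounded.

It follows that every tangent cone of $E$ at a boundary point is a minimizing cone with totally geodesic regular part. Since its singular set has codimension at least seven, the boundary of such a cone is a union of hyperplanes. There is only one, because two would meet in too large a singular set. Hence every boundary point is regular.

Finally, $h>0$, so $E$ is star-shaped and thus connected. A connected open set with smooth boundary and $A\ge0$ is convex. ∎

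The recession cone of a symmetric convex set is a linear subspace. Hence $E=K\times\mathbb R^{n-k}$ with $K\subset\mathbb R^k$ bounded. In the unconditional case the factors are coordinate subspaces. The set $K$ is itself a minimizer in $\mathbb R^k$, with the same constant $a$.

## 5. A sharp bound on the rank

**Proposition 7.** *Let $K\subset\mathbb R^k$, $k\ge2$, be a bounded convex symmetric minimizer with smooth boundary and $H=h-a$, where $a>0$. Then*
$$(k+1)\,a^2\le4.$$

For centrally symmetric sets the proof uses only stability. As a statement about stable sets the bound is sharp: equality holds for the ball of radius $\sqrt{k+1}$.

*Proof.* On $\partial K$ we have $\mathcal Lx=-x+a\nu$ and $\mathcal L\nu=-|A|^2\nu$. Put
$$M=\langle\nu\otimes\nu\rangle,\qquad C=\langle x\otimes\nu\rangle,\qquad d=1-\langle|A|^2\rangle\le1.$$
Integration by parts gives
$$\langle x\otimes x\rangle=\mathrm{Id}-M+aC,\qquad\langle(|A|^2-1)\,x\otimes\nu\rangle=-aM. \tag{13}$$

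The divergence theorem gives $P(K)\,C=\int_K(\mathrm{Id}-x\otimes x)\,d\gamma$, so $C$ is symmetric. It is also positive definite. Indeed, by Prékopa's theorem, each one-dimensional marginal of $1_K\gamma$ has density $g\varphi$ with $g$ even, log-concave and compactly supported. Such a $g$ is a mixture of indicators of intervals $[-t,t]$, and $\int_{-t}^t(1-s^2)\varphi(s)\,ds=2t\varphi(t)>0$.

Let $u$ be an odd function and $b=\langle u\nu\rangle$. The components of $u\nu-b$ are even and have mean zero. In the centrally symmetric case, summing their stability inequalities gives
$$\langle|\nabla u|^2-u^2\rangle+2b\cdot\langle(|A|^2-1)u\nu\rangle+(2+d)|b|^2\ge0. \tag{14}$$

In the unconditional case $M$ and $C$ are diagonal, and we need (14) only for $u=x_i$ and $u=\nu_i$. The $i$-th component of $u\nu-b$ is unconditional. For $j\ne i$ we have $b_j=0$, and [BCJ, Theorem 3] gives two possibilities.

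* $K$ is rotationally invariant in the $(x_i,x_j)$-plane. Then a rotation by $\pi/4$ turns $u\nu_j$ into an unconditional function of mean zero.
* The function $R=x_i\nu_j-x_j\nu_i$ has no zero on $\partial K\cap\{x_ix_j\ne0\}$. Since $LR=0$, we have $Q(f)=\langle R^2|\nabla(f/R)|^2\rangle\ge0$ for $f$ supported in this set. By density, $Q\ge0$ on smooth functions vanishing on $\{x_ix_j=0\}$.

In either case $Q(u\nu_j)\ge0$, so (14) holds.

Let $e_i$ be an orthonormal eigenbasis of $M$ (the coordinate basis in the unconditional case). Let $m_i$ be the eigenvalues, so that $\sum m_i=1$, and let $c_i=e_i\cdot Ce_i$.

For $u=e_i\cdot\nu$ we have $b=m_ie_i$, and (14) reads
$$(1+2m_i)\langle(|A|^2-1)(e_i\cdot\nu)^2\rangle+(2+d)m_i^2\ge0.$$
Dividing by $1+2m_i$ and summing gives
$$d\le(2+d)\sum_i\frac{m_i^2}{1+2m_i}. \tag{15}$$

For $u=x\cdot C^{-1}e_i$ we have $b=e_i$. By (13), inequality (14) reads $2+d\ge a(1+2m_i)\,e_i\cdot C^{-1}e_i$. Since $e_i\cdot C^{-1}e_i\ge1/c_i$, we get $2+d>0$ and
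$$c_i\ge\frac{a(1+2m_i)}{2+d}. \tag{16}$$

*Case 1: $d\le2/(k+1)$.* Summing (16) gives $\langle h\rangle\ge a(k+1)/2$. The trace of (13) gives $\langle h\rangle^2\le\langle|x|^2\rangle=k-1+a\langle h\rangle$. Hence
$$k-1\ge\langle h\rangle\big(\langle h\rangle-a\big)\ge\tfrac14a^2(k+1)(k-1),$$
as required.

*Case 2: $d>2/(k+1)$.* Cauchy–Schwarz and (13) give $c_i^2\le m_i(1-m_i+ac_i)$, that is,
$$c_i(c_i-am_i)\le m_i(1-m_i).$$
By (16), $c_i-am_i\ge a(1-dm_i)/(2+d)\ge0$. Therefore
$$\frac{a^2(1-dm_i)}{(2+d)^2}\le\frac{m_i(1-m_i)}{1+2m_i}=m_i-\frac{3m_i^2}{1+2m_i}.$$
Summing and using (15), we find
$$a^2\le\frac{2(1-d)(2+d)}{k-d}.$$
The derivative of the right side in $d$ has the sign of $2-k-2kd+d^2$, which is nonpositive on $[0,1]$. At $d=2/(k+1)$ the right side equals $4/(k+1)$. ∎

## 6. A volume comparison

To apply Proposition 7 we need a lower bound on $a$. We use the formula
$$\int_0^\infty e^{bt-ct^2}dt=\sqrt{\pi/c}\;e^{b^2/4c}\,\Phi\big(b/\sqrt{2c}\big),$$
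and define the increasing function
$$G(a)=\int_0^\infty e^{at-t^2}dt,\qquad\text{so that}\qquad G(\sqrt2\,s)=\frac{\Phi(s)}{\sqrt2\,\varphi(s)}. \tag{17}$$

**Proposition 8.** *Let $K\subset\mathbb R^k$ be a bounded convex set with smooth boundary and $H=h-a$, where $a>0$. Then*
$$\frac{\gamma(K)}{P(K)}\le1.81\quad\text{if }a\le1,\qquad\qquad\frac{\gamma(K)}{P(K)}\le G(a)\quad\text{if }a\le\tfrac56.$$

*Proof.* Convexity gives $h\ge a$ on $\partial K$. For real $h\ge a$ and $0<r\le1$, put
$$p(r,h)=r^{h(h-a)}e^{(1-r^2)h^2/2},\qquad\Psi(h)=h\int_0^1p(r,h)\,dr.$$
We first prove the two bounds for $\sup\Psi$, and then show that $\gamma(K)/P(K)\le\sup\Psi$.

**Step 1: bounds on $\Psi$.** Let $a\le1$ and $\xi=a/(3h)\in(0,\frac13]$. Make the Wilson–Hilferty substitution $r=u^{3/2}$, with $u=1-2t/(3h)$. Then $\Psi(h)=\int_0^{3h/2}e^{\ell(t)}dt$, where
$$\ell=\tfrac32h^2\beta\log u+\tfrac12h^2(1-u^3),\qquad\beta=1-\frac ah+\frac1{3h^2}\ge(1-\xi)^3.$$
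We have $\ell(0)=0$ and $\ell'(0)=a-\xi/a$. By the arithmetic–geometric mean inequality,
$$-\ell''=\tfrac23(\beta u^{-2}+2u)\ge2\beta^{1/3}\ge2(1-\xi).$$
Hence
$$\Psi(h)\le\int_0^{a/(2\xi)}\exp\big(at-t^2+\xi(t^2-t/a)\big)\,dt. \tag{18}$$

The integrand is at most $e^{(1-\xi)(t-t^2)}$, which is convex in $\xi$. For $\xi\le\frac14$ we extend the integral to $(0,\infty)$, and for $\xi\ge\frac14$ we extend it to $(0,2)$. So $\Psi$ is at most the largest of
$$\int_0^\infty e^{t-t^2}dt=1.730\ldots,\quad\int_0^\infty e^{\frac34(t-t^2)}dt=1.801\ldots,\quad\int_0^2e^{\frac23(t-t^2)}dt=1.73\ldots$$
Thus $\Psi\le1.81$.

Convexity in $\xi$ also shows, from (18), that $\Psi\le\max\{G(a),G_1(a)\}$, where
$$G_1(a)=\int_0^\infty e^{at-t^2+(t^2-t/a)/3}dt.$$
The integrand $\rho(t)$ of $G_1-G$ has the sign of $t-1/a$. So at any zero of $G_1-G$,
$$(G_1-G)'(a)>\int_0^\infty t\rho\,dt=\int_0^\infty(t-1/a)\rho\,dt>0.$$
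Since $G_1(\frac56)=1.505\ldots<1.522\ldots=G(\frac56)$, it follows that $G_1<G$ on $(0,\frac56]$. Thus $\Psi\le G(a)$ when $a\le\frac56$.

**Step 2: a monotone supersolution.** Fix $T>\sup\Psi$ and define
$$\Theta(r,h)=\frac{T-h\int_r^1p(t,h)\,dt}{p(r,h)}>0.$$
Then $\Theta(1,h)=T$ and $\Theta_r=-q(r,h,\Theta)$, where
$$q(r,h,\vartheta)=\frac{\vartheta h\big((1-r^2)h-a\big)}r-h.$$
For $\vartheta>0$, the function $q$ is convex in $h$. Put
$$\Omega=2(1-r^2)h-a,\qquad g=q_h(r,h,\Theta)=\Theta\Omega/r-1.$$
Differentiating the equation for $\Theta$ in $h$ gives $p\,\Theta_h=\int_r^1pg\,dt$. We claim that
$$r<1\ \text{ and }\ g(r,h)<0\quad\Longrightarrow\quad\Theta_h(r,h)<0. \tag{19}$$

Fix $h$. Then $g\to+\infty$ as $r\to0$. At a zero of $g$ we have $\Omega>0$ and
$$rg_r=(1-r^2)h^2-1-\frac{4r^2h}\Omega.$$
The right side is strictly decreasing in $r$ on $\{\Omega>0\}$. If $g(r)<0<g(r')$ for some $r'>r$, there would be zeros $r_1<r<r_2$ with $g_r(r_1)\le0\le g_r(r_2)$, which is impossible. So $g\le0$ on $[r,1]$, and (19) follows.

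Now let
$$\widetilde\Theta(r,h)=\min_{a\le h'\le h}\Theta(r,h').$$
This function is positive, locally Lipschitz and nonincreasing in $h$. If $r<1$ and the minimum is attained at $h'<h$, then $\Theta_h(r,h')\ge0$. By (19) and convexity, $q(r,\cdot,\widetilde\Theta)$ is then nondecreasing on $[h',h]$. Hence, for each $h$ and almost every $r$,
$$\widetilde\Theta_r(r,h)=-q(r,h',\widetilde\Theta)\ge-q(r,h,\widetilde\Theta). \tag{20}$$

**Step 3: comparison.** On $\partial K$ let
$$d\sigma_r=(2\pi)^{-k/2}r^{k-1}e^{-r^2|x|^2/2}\,d\mathcal H^{k-1},$$
so that $\frac d{dr}\gamma(rK)=\int h\,d\sigma_r$. Apply the divergence theorem on $\partial K$ to the field $\widetilde\Theta(r,h)e^{-r^2|x|^2/2}x^\top$. We have
$$\operatorname{div}x^\top=k-1-hH,\qquad x^\top\cdot\nabla h=A(x^\top,x^\top)\ge0.$$
Since $\widetilde\Theta$ is nonincreasing in $h$, this gives
$$\int\widetilde\Theta\,(k-1-r^2|x|^2)\,d\sigma_r\ge\int\widetilde\Theta\,h\big((1-r^2)h-a\big)\,d\sigma_r.$$
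Combining this with (20), for almost every $r$,
$$\frac d{dr}\int\widetilde\Theta\,d\sigma_r\ge\int h\,d\sigma_r=\frac d{dr}\gamma(rK).$$
Integrating over $[r,1]$ gives $T\,P(K)\ge\gamma(K)-\gamma(rK)$. Let $r\to0$ and $T\downarrow\sup\Psi$. ∎

## 7. Proofs of the theorems

Fix $v>1/2$ and $n\ge n_0(v)$. Let $K\times\mathbb R^{n-k}$ be any minimizer for $I_n(v)$, as in Section 4.

**Proof of Theorem 1.** Coordinate slabs are unconditional, so it suffices to treat the centrally symmetric class. Let $v\ge3/4$. Comparison with the slab gives
$$P(K)\le2\varphi\big(\Phi^{-1}(7/8)\big)=0.4117\ldots,\qquad\text{so}\qquad\gamma(K)/P(K)>1.82.$$
Proposition 8 gives $a>1$, and Proposition 7 then gives $k\le2$.

Suppose $k=2$. By Milman's theorem [Mi], every centrally symmetric planar minimizer is a centered disk, a symmetric strip, or the complement of one of these. So $K$ is a disk. Its radius $r$ satisfies $r-1/r=a\le2/\sqrt3$, whence $v\le1-e^{-3/2}<0.78$.

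At volume $3/4$ the disk has perimeter $0.4162\ldots$. On $[3/4,v]$, the derivative of perimeter with respect to volume is at least $-2/\sqrt3>-1.155$ for disks. For slabs it is at most $-\Phi^{-1}(7/8)<-1.150$. So at volume $v$ the disk's perimeter exceeds the slab's by more than $0.004$, a contradiction.

Thus $k=1$ for every minimizer and every $n\ge n_0(v)$. By monotonicity, $I_n(v)=I_1(v)$ for all $n$. A minimizer in any dimension therefore remains a minimizer after multiplication by $\mathbb R^{n_0(v)}$, and so it is a slab. ∎

**Proof of Theorem 2.** By Theorem 1 we may assume $v<3/4$. Put $s=\Phi^{-1}(v)<0.675$, so that $k(v)\ge4$. If $k\ge5$, Proposition 7 gives $a\le\sqrt{2/3}<5/6$. By Proposition 8, (11), (1) and (17),
$$G(a)\ge\frac v{P(K)}\ge\frac{\Phi(s)}{\sqrt2\,\varphi(s)}=G(\sqrt2\,s).$$
Hence $a\ge\sqrt2\,s$, and $k+1\le4/a^2\le2/s^2$. In all cases $k\le k(v)$.

It follows that $I_n(v)=I_{k(v)}(v)$ for all large $n$, and hence, by monotonicity, for all $n\ge k(v)$. A minimizer in any such dimension remains a minimizer after multiplication by $\mathbb R^{n_0(v)}$. It therefore has the stated form. ∎

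**Proof of Theorem 3.** The function $J=\lim_nJ_n$ is concave, satisfies $J\le I_n$ for every $n$, and equals $I_\infty$ on $(1/2,1)$. At a point $v>1/2$ where $J$ is differentiable, Lemma 4 shows that the minimizers in high dimension have $a=-J'(v)$. By Proposition 8,
$$-J'(v)>\tfrac56\qquad\text{or}\qquad v/J(v)\le G(-J'(v)). \tag{21}$$

Let $B_0(v)=\sqrt2\,\theta\,\varphi(\Phi^{-1}(v/\theta))$. This function is concave, and (17) gives $v/B_0=G(-B_0')$. Its slope is $-5/6$ at
$$v_1=\theta\,\Phi\Big(\frac5{6\sqrt2}\Big)=0.6947\ldots,\qquad\text{where}\quad B_0(v_1)=0.4562\ldots$$
Let $B$ equal $B_0$ up to $v_1$, and its tangent line afterwards. On $[1/2,3/4]$,
$$B\ge B_0,\qquad-B'\le\tfrac56,\qquad v/B\ge G(-B').$$
By (21), $J'\le B'$ almost everywhere on $\{J<B\}$. So if $J<B$ at some point of $[1/2,3/4]$, then $J(3/4)<B(3/4)$.

However, $B(3/4)=0.410\ldots$, while Theorem 1 gives $J(3/4)=0.4117\ldots$. Hence $J\ge B\ge B_0$ on $[1/2,3/4]$. Finally, $\sqrt\pi\,B_0(1/2)=0.9608\ldots$. ∎

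**Remark on the spherical problem.** It is suggested in [BCJ, Appendix B] that Gaussian minimizers might be obtained as a Poincaré limit of Viana's classification [V] of antipodal isoperimetric regions in spheres. None of the proofs above uses that classification. I could not verify one step in the arXiv version of its proof: the case $\beta_0=0$ of the lemma asserting that critical points of the auxiliary function $F$ give test fields of mean zero.
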